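\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=2.7cm]{geometry}

\newcommand{\KK}{\mathbb K}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fp}{\mathfrak p}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Hom}{Hom}

\newtheorem{theorem}{Theorem}[section]
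\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[Symmetric tensors on spherical varieties]{Symmetric tensors and root subgroups\\ on spherical varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be an arbitrary spherical variety for a connected reductive group $G$ in characteristic zero. We determine the $G$-module of global symmetric tensor fields on $X$ in every degree. Its graded character is given by one closed formula in terms of the weight lattice, the spherical roots, and the $B$-stable prime divisors of~$X$. The formula has the shape of the monopole formula for Coulomb branches, and it comes from an explicit description of the associated graded algebra of the ring of functions on the cotangent bundle. In degree one it extends Demazure roots to all spherical varieties. For complete $X$ this gives the $G$-module $\Lie\Aut(X)$ and the weights and multiplicities of all $B$-root subgroups.
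\end{abstract}

\maketitle

\section*{Introduction}

Consider a normal variety $X$ over an algebraically closed field $\KK$ of characteristic zero. Its \emph{algebra of symmetric tensors} is
\[
\cS(X)=\bigoplus_{k\ge0}H^0(X_{\rm reg},S^kT_X)=\KK[T^*X_{\rm reg}];
\]
see \cite{BL} for examples and general properties. In degree zero it consists of the regular functions and in degree one of the vector fields. For complete $X$ the latter form the Lie algebra of the automorphism group.

If $X$ is toric, then $\cS(X)$ can be read off from the rays of the fan. In degree one this is Demazure's description of root subgroups \cite{De70}, and the higher degrees are the commutative counterpart of Musson's description of differential operators \cite{Mu}. The answer is also classical for flag varieties \cite{De77,He,Bro} and for symmetric spaces \cite{KR}. The base affine space is treated in \cite{GR}, and other horospherical homogeneous spaces are studied in \cite{FL}.

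All these varieties are spherical: a Borel subgroup $B$ of a connected reductive group $G$ acts on them with an open orbit. Extending Demazure's theory to spherical varieties is an old problem. Automorphisms of regular and wonderful varieties were studied in \cite{BB,Pe09,Pe12}, and those of toroidal horospherical varieties in \cite{BHK}. Arzhantsev and Avdeev \cite{AA} proposed to approach the general case through \emph{$B$-root subgroups}, that is, additive one-parameter groups of automorphisms normalized by~$B$. Avdeev and Zhgoon \cite{AZ} described them on the open set given by the local structure theorem. For horospherical varieties they classified the standard ones, and they found all of them when the variety is complete and $G$ has semisimple rank one. The main difficulty left open there is to decide which vector fields extend across the colors.

In this paper we compute the $G$-module $\cS(X)$ for every spherical variety and in all degrees at once. Our main result, Theorem~\ref{main}, includes the formula
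\[
\ch\cS(X)=\sum_{\lambda\in M^+}q^{m(\lambda)}\,\mathsf P_\lambda(q)\,\mathsf H_\lambda(q).
\]
Here $M^+$ is the set of weights of $X$ that are dominant for the little Weyl group $W$, the series $\mathsf P_\lambda$ counts the invariants of the stabilizer of $\lambda$ in $W$, and $\mathsf H_\lambda$ is a character of Hall--Littlewood type. The exponent $m(\lambda)$ is an explicit piecewise linear function involving the $W$-translates of the $G$-stable prime divisors and of the colors of type~$(T)$. There is no restriction on the colored fan, the singularities, or the types of the spherical roots. For $X=G/H$ the formula computes the dimensions of all spaces $\Hom_H(V,S^k(\fg/\fh))$, where $V$ is a simple $G$-module and $H$ need not be reductive. For toric $X$ the solutions of $m(\lambda)=1$ are the Demazure roots, and they play the same role in general.

Sums of this shape are known as monopole formulas. They were introduced in \cite{CHZ}, combined with Hall--Littlewood polynomials in \cite{CHMZ}, and established for Coulomb branches in \cite{BFN} by means of a filtration, which served as a model for ours. Relative Langlands duality \cite{BSV,Na} suggests that the cotangent bundles of certain smooth affine spherical varieties are Coulomb branches in a generalized sense; see \cite{Ch} for a result of this kind on symmetric spaces. Weyl group translates of colors appear in that theory in \cite{Sa,SW}. Our proof does not use the duality.

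The proof starts from Knop's Galois covering of the cotangent bundle \cite{Kn90,Kn94}, which expands a tensor as a Laurent polynomial with horospherical coefficients. Toric schemes over discrete valuation rings give the conditions on the leading coefficient in codimension one. The key step is that there are no further conditions. We deduce this from the existence of good minimal models and the seminormality of log canonical centers.

The contents are as follows. Notation and quoted results are in \S\,\ref{s1}, and the horospherical model is computed in \S\,\ref{s2}. We study Knop's covering in \S\,\ref{s3} and determine the action of its Galois group in \S\,\ref{s4}. Necessary conditions on leading terms are found in \S\,\ref{s5} and shown to be sufficient in \S\,\ref{s6}. Vector fields and root subgroups are the subject of \S\,\ref{s7}.

\section{Preliminaries}\label{s1}

\subsection{Notation}
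Passing to a finite covering, we assume that $G$ is the product of a torus and a simply connected group. Fix a maximal torus $T\subset B$. Let $\Delta$ be the root system and $W_G$ the Weyl group. We identify $\fg$ with $\fg^*$ by an invariant form that is positive definite on the characters of $T$. The simple $G$-module with extreme weight $\lambda$ is denoted by $V(\lambda)$. The group $\KK^\times$ acts on vector bundles by scaling, and $\ch$ denotes the graded $G$-character, with $q$ recording the degree. For a rational number $a$ put $a_-=\max(0,-a)$.

\subsection{Invariants of a spherical variety}
The facts below can be found in \cite{Kn91,Ti}. Let $X$ be a spherical $G$-variety of positive dimension with open orbit $O$. Removing the orbits of codimension at least two does not change $\cS(X)$, so until \S\,\ref{s7} we assume that there are none. In particular, $X$ is smooth.

Let $M$ be the weight lattice and $N$ its dual. Put $\fa=N\otimes\KK$ and regard its elements as linear functions on $\fa^*=M\otimes\KK$. For $\lambda\in M$ let $f_\lambda^X$ be the $B$-semiinvariant rational function of weight $\lambda$, normalized at a base point. Let $P=LP_u$, with $L\supset T$, be the stabilizer of the open $B$-orbit and $P^-$ the opposite parabolic subgroup. Then $M$ consists of characters of $L$, and $\dim O=\rk M+\dim P_u$. Let $L_0\subset L$ be the common kernel of $M$ and put $A=L/L_0$.

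Let $\cD^B$ and $\cD^G$ be the sets of $B$-stable and $G$-stable prime divisors; the elements of $\cD^B\setminus\cD^G$ are the colors. Define $\varkappa(D)\in N$ by $\la\varkappa(D),\lambda\ra=\ord_Df^X_\lambda$. The weight monoid $\Gamma$ consists of the $\lambda\in M$ that are nonnegative on $\varkappa(\cD^B)$.

The valuation cone is $\cV=\{n\in N_\QQ\mid\la n,\sigma\ra\le0\text{ for all }\sigma\in\Sigma\}$, where $\Sigma$ is the set of spherical roots. The map $\varkappa$ sends $\cD^G$ injectively to primitive vectors of $\cV$. Each $\sigma\in\Sigma$ is a nonnegative combination of simple roots. The orthogonal reflections $s_\sigma$ generate the little Weyl group $W$, which preserves $M$ and has fundamental chamber $\cV$. For $\beta\in W\Sigma$ put $\beta^\vee=2(\beta,\cdot)/(\beta,\beta)$. We call $\beta^\vee$, and also its zero set in $\fa^*$, a \emph{wall}. Put
\[
M^+=\{\lambda\in M\mid\la\sigma^\vee,\lambda\ra\ge0\text{ for all }\sigma\in\Sigma\}.
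\]
For $\lambda\in M^+$ the stabilizer $W_\lambda$ is generated by the $s_\sigma$ fixing $\lambda$. Let $\mathsf P_\lambda(q)=\prod_i(1-q^{d_i})^{-1}$ be the Hilbert series of the polynomial algebra $\KK[\fa^*]^{W_\lambda}$.

A simple root $\alpha$ moves at most two colors, and none exactly when it is a root of $L$. Define $\widetilde\alpha\in\ZZ^{\cD^B}$ by
\[
\widetilde\alpha=\begin{cases}
0&\text{if $\alpha$ moves no color},\\
D&\text{if $\alpha$ moves one color $D$, of type $(U)$},\\
2D&\text{if $\alpha$ moves one color $D$, of type $(N)$},\\
D^++D^-&\text{if $\alpha$ moves two colors $D^\pm$}.
\end{cases}
\]
Luna's relations say that $\varkappa(\widetilde\alpha)=\alpha^\vee|_M$. In the last case $\alpha$ and $D^\pm$ are said to be of type $(T)$. Then $\alpha\in\Sigma$ and $\la\varkappa(D^\pm),\alpha\ra=1$. Let $\cD^T$ be the set of colors of type~$(T)$.

\subsection{The factorial cover and the set $\Theta$}\label{cover}
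Call $X$ \emph{factorial} if the vectors $\varkappa(D)$, $D\in\cD^B$, form part of a basis of $N$. In that case we identify $\ZZ^{\cD^B}$ with a sublattice of $N$. Call $O$ \emph{nondegenerate} if the centralizer of $\fa^*$ in $G$ is $L$. By Luna's relations, the open orbit of a factorial variety is nondegenerate.

For arbitrary $X$, the line bundles $\mathcal O(D)$, $D\in\cD^B$, define a torsor $\widehat X\to X$ under a torus $C$. It is a spherical $(G\times C)$-variety, and we mark its invariants with hats. It has the same $B$-stable prime divisors as $X$, with the same types. These divisors are principal on $\widehat X$, so $\widehat X$ is factorial. The cone $\widehat\cV$ is the preimage of $\cV$, so $\widehat W=W$. With $\fc=\Lie C$, the subspace $\fa^*\subset\widehat\fa^*$ is given by $\fc=0$, and $T^*X$ is the quotient by $C$ of the subvariety $\{\fc=0\}\subset T^*\widehat X$.

The action of $W$ on $\widehat N$ preserves $\ZZ^{\cD^B}$. Explicitly, if $\sigma^\vee=\sum c_\alpha\alpha^\vee$ is the expansion in simple coroots, then
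\begin{equation}\label{action}
s_\sigma(D)=D-\la\varkappa(D),\sigma\ra\sum_\alpha c_\alpha\widetilde\alpha .
\end{equation}
In particular, $s_\alpha D^\pm=-D^\mp$ for $\alpha$ of type $(T)$. We order $\ZZ^{\cD^B}$ coordinatewise. Since all $c_\alpha$ are nonnegative, for every $w\in W$ we have
\begin{equation}\label{mono}
\varkappa(\theta)\in\cV\ \Longrightarrow\ w\theta\ge\theta,
\qquad
\varkappa(\theta)\in-\cV\ \Longrightarrow\ w\theta\le\theta .
\end{equation}

\begin{definition}
Put $\Theta^T=\{\theta\in W\cD^T\mid\theta\ge0\}$ and $\Theta=W\cD^G\sqcup\Theta^T$. For $\lambda\in M$ write $\la\theta,\lambda\ra=\la\varkappa(\theta),\lambda\ra$ and put
\[
e_\lambda=\prod_{\theta\in\Theta}\varkappa(\theta)^{\la\theta,\lambda\ra_-}\in\KK[\fa^*].
\]
\end{definition}

The set $\Theta$ is finite, and $\varkappa(\theta)\ne0$ for all $\theta\in\Theta$. Its elements are nonnegative and primitive in $\ZZ^{\cD^B}$, so no two of them are proportional. Their images in $N$ may well be proportional.

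\subsection{Two results from birational geometry}
These results are stated in the literature over $\mathbb C$ and hold over $\KK$ by the Lefschetz principle.

\begin{theorem}[{\cite[Theorem 1.1, Lemma 2.4, Corollary 2.9]{HX}}]\label{HX}
Let $(V,\Xi)$ be a $\QQ$-factorial dlt pair, projective over a normal variety $U$. Suppose that $K_V+\Xi$ is semiample over an open set $U^0\subset U$ whose preimage meets every stratum of $\lfloor\Xi\rfloor$. Then the minimal model program over $U$ with ample scaling ends with a model on which the log canonical divisor is semiample over $U$. It contracts all divisors in the relative stable base locus of $K_V+\Xi$.
\end{theorem}

\begin{theorem}[{\cite[\S\,4]{Am}, \cite[Chapter 6]{Fu}; see also \cite{KK}}]\label{Am}
Let $\phi\colon V\to U$ be projective with $\phi_*\mathcal O_V=\mathcal O_U$, and let $(V,\Xi)$ be log canonical with $K_V+\Xi\sim_\QQ0$. Then the image of a log canonical center is seminormal. It is normal outside the images of log canonical centers that it strictly contains.
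\end{theorem}

\section{The horospherical model}\label{s2}

\subsection{The modules $R_\lambda$}
Put $O_0=G/L_0P_u^-$, and let $f^0_\lambda$ be the $B$-semiinvariant function of weight $\lambda$ on $O_0$ that equals $1$ at the base point. The bundle $T^*O_0$ is an $A$-torsor over
\[
Q=G\times_{P^-}(\fa^*\oplus\fp_u^-).
\]
The natural map $Q\to\fg^*$ is projective, and the projection $\psi\colon Q\to\fa^*$ is smooth with irreducible fibers. For $\lambda\in M$ let $\cL_\lambda$ be the line bundle on $G/P^-$ whose fiber at the base point has weight $\lambda$. We use the same symbol for its pullback to $Q$. Put
\[
R_\lambda=H^0(Q,\cL_\lambda),\qquad \cK=\KK(T^*O_0).
\]
Then $\KK[T^*O_0]=\bigoplus R_\lambda$. Let $\cK_\lambda\subset\cK$ be the space of rational sections of $\cL_\lambda$, so that $\cK_0=\KK(Q)$ and $f_\lambda^0\in\cK_\lambda$. For $a\in\fa$ let $\partial_a$ be the derivation of $\cK$ acting on $\cK_\lambda$ by $\la a,\lambda\ra$. Up to sign it is the Poisson bracket with~$a$.

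The letter $h$ always denotes an irreducible homogeneous polynomial on $\fa^*$. For $x\in\cK_\lambda$ let $\ord_hx$ be the order of this section along the prime divisor $\{h=0\}\subset Q$.

By Richardson's theorem, applied in the centralizer of $\xi\in\fa^*$, the fiber $\psi^{-1}(\xi)$ has a dense $G$-orbit. This orbit consists of the points whose image in $\fg^*$ has an orbit of dimension $2\dim P_u$. The union $Q^\circ$ of these dense orbits is open, and $Q\to\fg^*$ is quasi-finite on it. Hence $Q\to\overline Q=\Spec\KK[Q]$ is birational and restricts to an open embedding of $Q^\circ$. If $O$ is nondegenerate, then a general fiber of $\psi$ is a single orbit $G/L$. In that case the $(G\times\KK^\times)$-stable prime divisors of $Q$ are exactly the divisors $\{h=0\}$.

\subsection{The character of $R_\lambda$}
Let $P'$ be a parabolic subgroup with Levi subgroup $L$. Take a Richardson element $e\in\fp'_u$ and an $\mathfrak{sl}_2$-triple for $e$ with neutral element $\mathsf h$. Since $[\fp',e]=\fp'_u$ and $\fg_e\subset\fp'$, we have $\mathsf h\in\fp'$. Regard $\lambda\in M$ as a character of $\fp'$ and put $\delta_{P'}(\lambda)=\lambda(\mathsf h)/2$. All choices are conjugate under $P'$, so this is well defined.

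Let $\Delta_\lambda$ be the set of roots $\alpha\in\Delta\setminus\Delta_L$ such that either $\la\alpha^\vee,\lambda\ra>0$, or $\la\alpha^\vee,\lambda\ra=0$ and $\alpha>0$. It is the set of roots of the unipotent radical of a parabolic subgroup $P(\lambda)$ with Levi subgroup $L$. Put
\begin{gather}
\mathsf H_\lambda(q)=\sum_{w\in W_G/W_L}w\left(\frac{e^\lambda}{\prod_{\alpha\in\Delta_\lambda}(1-e^{-\alpha})(1-qe^\alpha)}\right),\label{defH}\\
d(\lambda)=\delta_{P(\lambda)}(\lambda)-\delta_P(\lambda),\qquad
m(\lambda)=d(\lambda)+\sum_{\theta\in\Theta}\la\theta,\lambda\ra_-.\label{defm}
\end{gather}
If $L=T$, then $d(\lambda)=\sum_{\alpha>0}\la\alpha^\vee,\lambda\ra_-$. For dominant $\lambda$ the next proposition is the familiar computation of \cite{He,Bro}.

\begin{proposition}\label{R}
For $\lambda\in M$ the following assertions hold.
\begin{enumerate}
\item[(a)] $R_\lambda$ is a free $\KK[\fa^*]$-module and $\ch(R_\lambda/\fa R_\lambda)=q^{d(\lambda)}\mathsf H_\lambda(q)$.
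\item[(b)] $d(\lambda)$ is a nonnegative integer, which vanishes if and only if $\lambda$ is dominant for~$G$.
\item[(c)] The restriction map $\widehat R_\lambda\to R_\lambda$ is surjective.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) Define $Q'$, $\cL'_\lambda$, $R'_\lambda$ using $P'=P(\lambda)$ in place of $P$. The bundle $\cL'_\lambda$ is nef, the canonical bundle of $Q'$ is trivial, and $Q'\to\fg^*$ is projective and generically finite. By Kawamata--Viehweg vanishing, $\cL'_\lambda$ has no higher cohomology. The Koszul complex of a basis of $\fa$ shows that the same holds on the zero fiber $T^*(G/P'^-)$. It also shows that $R'_\lambda$ is free and that $R'_\lambda/\fa R'_\lambda$ is the space of sections on this fiber. The fixed point formula gives the character $\mathsf H_\lambda(q)$.

Let $L_1$ be the centralizer of $\fa^*$ and $\fa^r\subset\fa^*$ the set of elements with centralizer $L_1$. As $\lambda\in\fa^*$, we have $P\cap L_1=P'\cap L_1$. By the Jordan decomposition, the parts of $Q$ and $Q'$ over $\fa^r$ are both equal to
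\[
G\times_{P^-\cap L_1}\bigl(\fa^r+(\fp_u^-\cap\mathfrak l_1)\bigr),
\]
with the same line bundle. This identification is compatible with the maps to $\fg^*$, so it identifies $\overline Q$ with $\overline{Q'}$ and $Q^\circ$ with $Q'^\circ$. Thus $Q$ and $Q'$ are isomorphic outside subsets of codimension at least two. The identification $\cL'_\lambda\dashrightarrow\cL_\lambda$ has zeros and poles only over hyperplanes of $\fa^*$. After multiplication by a homogeneous element of $\KK(\fa^*)$, say of degree $d$, it becomes an isomorphism on the common open set. Hence $R_\lambda$ is $R'_\lambda$ with degrees raised by $d$.

To find $d$, take a point $z\in Q^\circ$ with $\psi(z)=0$ and a Jacobson--Morozov cocharacter $\mathsf h(t)$ for its image in $\fg^*$. The subgroup $(\mathsf h(t),t^{-2})$ of $G\times\KK^\times$ fixes $z$. Its weights on the fibers of $\cL_\lambda$ and $\cL'_\lambda$ are $-2\delta_P(\lambda)$ and $-2\delta_{P'}(\lambda)$. Their difference is $2d$, so $d=d(\lambda)$.

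(b) By (a), the lowest degree in $R_\lambda$ is $d(\lambda)$. The degree zero part is $H^0(G/P^-,\cL_\lambda)$.

(c) The proof of (a) applies to any subspace between $\fa^*$ and $\widehat\fa^*$. Descend one hyperplane $\{c=0\}$ at a time. At each step the kernel of restriction consists of the multiples of $c$, and comparison of characters gives surjectivity.
\end{proof}

\section{The Galois covering of the cotangent bundle}\label{s3}

\subsection{The logarithmic cotangent bundle}\label{logcot}
Choose a smooth projective toroidal embedding $Y$ of $O$ containing $X$. Its fan $\mathfrak F$ subdivides $\cV$. The complement of the colors in $Y$ is $P_u\times\cT$, where $\cT$ is the toric $A$-variety with fan $\mathfrak F$.

Let $Z$ be the logarithmic cotangent bundle of $Y$. Its boundary $\partial Z=Z\setminus T^*O$ has a component $Z_\rho$ for each primitive ray generator $\rho$ of $\mathfrak F$. The logarithmic tangent bundle is generated by $\fg$, so the moment map $Z\to\fg^*$ is projective. Let $\omega$ be the symplectic form and $\Omega$ its top power. The divisor of $\Omega$ on $Z$ is $-\partial Z$. A maximal cone $\cC\in\mathfrak F$ gives a closed orbit $G/P^-$ in $Y$, and the moment map identifies the part $Q_\cC$ of $Z$ over this orbit with $Q$.

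Let $D\in\cD^G$ and $\rho=\varkappa(D)$. If $t$ is a local coordinate defining $D$ and $p$ is the conjugate coordinate on $T^*X$, then $r_\rho=tp$ is a coordinate on $Z$. Therefore the divisor $E_D=T^*X|_D$ defines the same valuation as the exceptional divisor of the blow-up of $\{t=r_\rho=0\}\subset Z$. On $Z_\rho$ the function $r_\rho$ is the residue, so it is globally defined. Its restriction to $Q_\cC$, for $\cC\ni\rho$, is the linear function $\pm\rho$.

Finally, let $Z_0\to Q$ be the bundle with fiber $\cT$ associated with the torsor $T^*O_0$. Each maximal cone $\cC$ gives a section $Q^0_\cC\subset Z_0$.

\subsection{Knop's construction}
In the rest of this section $O$ is nondegenerate. Let $\fa^r\subset\fa^*$ be the set of elements with centralizer $L$, and take $\xi\in\fa^r$ and $y\in\cT$. Consider the logarithmic covectors over $P_uy$ that annihilate $\fp_u$ and restrict to $\xi$ on $\fa$. They form one free $P_u$-orbit, which the moment map sends isomorphically onto $\xi+\fp_u$. Let $\kappa(y,\xi)$ be the one with moment $\xi$. We obtain a $G$-equivariant morphism
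\[
\kappa\colon Z_0|_{\fa^r}=(G\times_L\cT)\times\fa^r\longrightarrow Z.
\]
It commutes with scaling, and $\kappa^*f^X_\lambda=f^0_\lambda$ on $\cT\times\fa^r$. It also preserves the Liouville forms: both are given by the moment map in the directions of $G$ and vanish in the directions of $\fa^r$.

\begin{theorem}[Knop {\cite{Kn90}, \cite[\S\S\,3, 4, 7]{Kn94}; see also \cite[\S\S\,22, 23]{Ti}}]\label{Knop}
The map $\kappa$ makes $\cK$ a Galois extension of $\KK(T^*O)$ with group $W$, generated by $\KK(\fa^*)$. The group $W$ commutes with $G\times\KK^\times$, acts on $\KK[\fa^*]$ in the natural way, and satisfies $w\cK_\lambda=\cK_{w\lambda}$. Moreover, $\KK[T^*O]^G=\KK[Z]^G=\KK[\fa^*]^W$.
\end{theorem}

Let $\widetilde Z$ be the normalization of $Z$ in $\cK$. It maps to $\fa^*$, and away from the walls it is \'etale over $Z$. The algebra $\KK[Q]$ is the integral closure of the image of $\KK[\fg^*]$ in $\cK_0$. Hence $W$ acts on $\overline Q$, permuting the valuations $\ord_h$ of $\cK_0$, and there is a projective morphism $\pi\colon\widetilde Z\to\overline Q$.

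\begin{lemma}\label{chart}
The following assertions hold.
\begin{enumerate}
\item[(a)] The generic fiber of $\pi$ is the toric variety with fan $W\mathfrak F$ and open torus $\Spec\bigoplus\cK_\lambda$.
\item[(b)] Let $z\in Q^\circ$ with $\psi(z)$ on no wall, regarded as a point of $Q^0_\cC$. Then $Z_0\dashrightarrow\widetilde Z$ is an isomorphism near $z$. It identifies $Q^0_\cC$ with a lift of $Q_\cC$, and $f^X_\lambda/f^0_\lambda$ restricts to $1$ on this subvariety.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The lift $Z_0|_{\fa^r}\to\widetilde Z$ of $\kappa$ is birational. It is injective, because the maps to $\fg^*$ and $\fa^*$ recover the point of $G/L\times\fa^r$, after which the projection to $Y$ recovers the point of $\cT$. So it is an open embedding. Thus the generic fiber of $\pi$ contains the toric varieties with fans $w\mathfrak F$ as open subsets. These fans cover $N_\QQ$, so the union is complete and equals the whole fiber.

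(b) Over $\fa^r$ the map $\kappa\colon Q^0_\cC\to Q_\cC$ is the identity of $Q$. By normality its lift extends to a morphism $Q\to\widetilde Z$ over $\overline Q$. Near $z$ this is a section of $\pi$ and $\widetilde Z$ is \'etale over $Z$, so $\pi$ is smooth there.

Let $\lambda_1,\dots,\lambda_r$ be the basis of $M$ dual to the generators of $\cC$. Moving $z$ by $G$, we may assume that it lies over the open $B$-orbit of $G/P^-$. Then the $f^X_{\lambda_i}$ and the $f^0_{\lambda_i}$ are local equations of the boundary components of $\widetilde Z$ and $Z_0$, respectively. They identify the conormal bundles of these components along $Q$ with $\cL_{\lambda_i}$, equivariantly for $G$. The automorphism of $\cL_{\lambda_i}$ induced by $\kappa$ over $\fa^r$ is $G$-equivariant and is the identity at the points $(L,\xi)\in G/L\times\fa^r$. Hence $u=f^X_{\lambda_i}/f^0_{\lambda_i}$ restricts to $1$ on the section.

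By (a), no component of the divisor of $u$ through $z$ dominates $\overline Q$. Since $\pi$ is smooth with a section, this divisor is a pullback from $\overline Q$ near $z$. Restricting to the section shows that it is zero. Thus the birational map $\widetilde Z\dashrightarrow Z_0$ given by $(\pi,f^0_{\lambda_1},\dots,f^0_{\lambda_r})$ is regular and \'etale at $z$, hence a local isomorphism.
\end{proof}

By (a), a regular function on $T^*O$, or on its normalization in $\cK$, is a finite sum $f=\sum f_\lambda$ with $f_\lambda\in\cK_\lambda$. We call the $\lambda$ with $f_\lambda\ne0$ the \emph{weights} of $f$.

\subsection{Divisors on the covering}
Let $\widetilde{T^*X}$ be the normalization of $T^*X$ in $\cK$, and let $E$ be a prime divisor on it with valuation $v_E$. We say that $E$ \emph{lies over $h$} if its image in $\fa^*$ is dense in $\{h=0\}$. Since $Q$ is proper over $\fg^*$, the valuation $v_E$ has a center on $Q$. Define $n_E\in N$ by letting $\la n_E,\lambda\ra$ be the value of $v_E$ on a local generator of $\cL_\lambda$ at this center. Then
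\begin{equation}\label{ineq}
v_E(x)\ge\la n_E,\lambda\ra\quad\text{for }x\in R_\lambda.
\end{equation}
For $n\in N$ define the valuation
\[
v_{h,n}\Bigl(\sum f_\lambda\Bigr)=\min_\lambda\bigl(\ord_hf_\lambda+\la n,\lambda\ra\bigr).
\]

\begin{lemma}\label{div}
The following assertions hold.
\begin{enumerate}
\item[(a)] If $E$ dominates $\fa^*$, then $n_E=0$. If $E$ lies over $h$, then $n_E\in N\cap\KK h$.
\item[(b)] If $E$ lies over $h$, then the center of $v_E$ on $Q$ is the divisor $\{h=0\}$.
\item[(c)] If moreover $h$ is not a wall, then $v_E=v_{h,n_E}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\lambda_i$ and $a_i$ be dual bases of $M$ and $N$, and let $u_i$ be a local generator of $\cL_{\lambda_i}$ at the center. The moment map of $A$ on $T^*O_0$ is $\pm\psi$, so
\[
\omega=\omega_0\pm\sum_i da_i\wedge d\log u_i,
\]
where $\omega_0$ is a form on $Q$ regular at the center.

(a) The form $\omega$ is regular along $E$, and its residue is $\pm dn_E|_E$. Hence the linear function $n_E$ is constant on the image of $E$ in $\fa^*$.

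(b) Let $c\ge1$ be the codimension of the center. Choose local coordinates $z_j$ on $Q$ such that $z_1,\dots,z_c$ define the center. Up to a unit, $\Omega=z_1\cdots z_c\,\eta$, where $\eta$ is the product of the forms
\begin{equation}\label{forms}
d\log z_j\ (j\le c),\qquad dz_j\ (j>c),\qquad d\log u_i.
\end{equation}
These have at most logarithmic poles along $E$. If $e$ is the ramification index of $E$ over $T^*X$, we get
\begin{equation}\label{discr}
e-1=\ord_E\Omega\ge v_E(z_1)+\dots+v_E(z_c)-1 .
\end{equation}
The inertia group of $E$ fixes $\{h=0\}$ pointwise, so it is trivial or generated by a reflection $s_\beta$.

Suppose that $c\ge2$. Then $e=c=2$ and equality holds in \eqref{discr}. So the forms \eqref{forms} are a basis of the logarithmic differentials at the generic point of $E$. The vector field $\partial_{\beta^\vee}$ pairs with them to constants, not all zero. It therefore has nonzero image in the fiber of the logarithmic tangent bundle at that point. The inertia group acts trivially on this fiber, whereas $s_\beta$ changes the sign of $\partial_{\beta^\vee}$. This contradiction shows that $c=1$.

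(c) Now $e=1$, so $v_E(h)=1$ by \eqref{discr}, and $\omega$ is nondegenerate along $E$. The Hamiltonian fields $\partial_a$ preserve the local ring $\mathcal O_E$ and kill its uniformizer $h$. Hence they preserve every $h^k\mathcal O_E$. It follows that $v_E(\sum f_\lambda)=\min v_E(f_\lambda)$.
\end{proof}

If $h$ is not a wall, let $N_h(X)$ be the set of vectors $n_E$ for all $E$ lying over $h$. For any $h$ and $w\in W$ define $n_{h,w}\in N$ by
\begin{equation}\label{defn}
\ord_{w^{-1}h}(w^{-1}x)=\ord_hx+\la n_{h,w},\lambda\ra,\qquad x\in\cK_\lambda.
\end{equation}
This is possible because the two orders agree on $\cK_0$. The definitions give
\begin{equation}\label{cocycle}
n_{h,ww'}=n_{h,w}+w\,n_{w^{-1}h,w'},\qquad N_h(X)=n_{h,w}+w\,N_{w^{-1}h}(X).
\end{equation}

\begin{lemma}\label{segment}
Suppose that $h$ is not a wall.
\begin{enumerate}
\item[(a)] The set $N_h(O)$ consists of all lattice points of $\conv\{n_{h,w}\mid w\in W\}$.
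\item[(b)] Let $D\in\cD^G$ and suppose that $\rho=\varkappa(D)$ is not a wall. Then the divisors of $\widetilde{T^*X}$ over $E_D$ have the valuations $v_{\rho,\rho}\circ w$, $w\in W$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $\mathcal Z$ be the base change of $\widetilde Z$ to the local ring of $\overline Q$ at the generic point of $\{h=0\}$. It is a regular projective scheme over a discrete valuation ring. The complement of the generic torus consists of the toric boundary divisors and the divisors with valuations $v_{h,n}$, $n\in N_h(O)$. Choose an ample divisor supported on this complement. Its section ring is defined by monomial valuations, so it is $M$-graded. Thus $\mathcal Z$ is a complete toric scheme.

By \cite[Ch.~IV, \S\,3]{KKMS}, $\mathcal Z$ corresponds to a polyhedral subdivision of $N_\QQ$ with vertex set $N_h(O)$ and recession fan $W\mathfrak F$. The vertices lie on a line by Lemma~\ref{div}(a). Since $\mathcal Z$ is regular, consecutive vertices differ by a primitive vector. By Lemma~\ref{chart}(b), every maximal cone $\cC\in\mathfrak F$ is a cell, and so is every $n_{h,w}+w\cC$ by symmetry. In particular, all $n_{h,w}$ are vertices.

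It remains to show that an extreme vertex $n$ is one of the $n_{h,w}$. Take a maximal cell containing $n$ and the points of the line just beyond $n$. This cell has no other vertex, so it has the form $n+w\cC$. Two different cells cannot have the same recession cone of full dimension. Hence $n=n_{h,w}$.

(b) Apply Lemma~\ref{chart}(b) at the generic point of $\{\rho=0\}\subset Q$ and to a cone $\cC\ni\rho$. On the boundary divisor of $Z_0$ corresponding to $\rho$ we have $\kappa^*r_\rho=\pm\rho$ by construction. So the blow-up described in \S\,\ref{logcot} becomes the blow-up of the locus $\rho=0$ in that divisor. Its exceptional valuation is $v_{\rho,\rho}$. All other divisors over $E_D$ are conjugate to this one.
\end{proof}

\section{The action of the little Weyl group in the factorial case}\label{s4}

In this section $X$ is factorial. No element of $W\cD^G$ is a wall, since walls are combinations of colors. No color $D^\pm$ moved by a root $\alpha$ of type $(T)$ is a wall either: $s_\alpha$ makes it negative, and the only positive coroot with this property is $\alpha^\vee=D^++D^-$. Thus no element of $\Theta$ is a wall.

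For $\mu\in\Gamma$, the component of weight $\mu$ of the regular function $f^X_\mu$ is $f^0_\mu$ by Lemma~\ref{chart}(b), and $\ord_hf^0_\mu=0$. Hence every $n\in N_h(O)$ is nonnegative on $\Gamma$, that is,
\begin{equation}\label{pos}
N_h(O)\subset\ZZ_{\ge0}^{\cD^B}\quad\text{if $h$ is not a wall.}
\end{equation}

\subsection{Simple reflections}

\begin{proposition}\label{simple}
Let $\sigma\in\Sigma$ and $s=s_\sigma$.
\begin{enumerate}
\item[(a)] If $\sigma$ is a simple root of type $(T)$ and $h=D^\pm$ is one of its colors, then $n_{h,s}=h$. If $h=\sigma^\vee$, then $n_{h,s}\in\QQ\sigma^\vee$. For all other $h$ one has $n_{h,s}=0$.
\item[(b)] If $s\lambda=\lambda$ and $x\in\cK_\lambda$ is nonzero, then $\ord_{\sigma^\vee}(sx-x)>\ord_{\sigma^\vee}x$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: reduction to one spherical root.} If $\Sigma=\{\sigma\}$, put $O_\sigma=O$. Otherwise take a primitive vector $\nu$ in the relative interior of the facet $\cV\cap\sigma^\perp$ and choose $Y$ with a ray through $\nu$. Let $O_\sigma$ be the open orbit in the normal bundle of the corresponding divisor. It has the same $M$ and $P$ as $O$, and $\sigma$ is its only spherical root. This root is of type $(T)$ for $O_\sigma$ if and only if it is so for $O$, and then the vectors $\varkappa(D^\pm)$ are the same \cite{BM}.

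The punctured normal bundle of the open stratum of $Z_\nu$ is $T^*O_\sigma$. On punctured normal bundles, $\kappa$ induces Knop's map for $O_\sigma$, because the induced map has the same defining property. On functions this amounts to taking initial terms for the grading defined by $\nu$. Since $s\nu=\nu$, the automorphism $s$ preserves this grading, so it fixes $\KK(T^*O_\sigma)\subset\cK$. Thus $s$ is also the nontrivial element of the Galois group for $O_\sigma$. We may therefore apply the results of \S\,\ref{s3} to $O_\sigma=G/H$.

\emph{Step 2: a quadratic form.} Let $h$ be linear with $sh\ne h$. The invariant $h\cdot sh$ restricts to a nonzero quadratic form $\mathsf q$ on the fiber $\fh^\perp$ of $T^*O_\sigma$. Suppose that $\mathsf q$ has an $H$-semiinvariant linear factor. It spans an $H$-stable line $\fh'/\fh\subset\fg/\fh$, and $\fh'$ is a subalgebra.

We claim that $[\fh',\fh']\not\subset\fh$. Otherwise $\fh'$ normalizes $\fh$. As $N_G(H^0)=N_G(H)$ and $N_G(H)/H$ is diagonalizable \cite{BP}, the linear factor then comes from a $G$-invariant vector field. That is, it is a linear element of $\KK[\fa^*]^s$ dividing $h\cdot sh$, which contradicts $sh\ne h$. In particular, $\mathsf q$ is never a square, since a square root of $\mathsf q$ would be $H^0$-invariant.

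It follows that $\fh'=\fh+[\fh',\fh']$ is algebraic. We obtain a subgroup $H'\supset H$ with $H'/H$ connected of dimension one. By \cite[\S\,4]{Kn91}, subgroups $H'\supset H$ with $H'/H$ connected correspond to colored subspaces $(\mathcal E,\mathcal F)$. Here $\mathcal F$ is a set of colors, and $\mathcal E\subset N_\QQ$ is a subspace generated as a cone by $\varkappa(\mathcal F)$ and some invariant valuations. The weight lattice of $G/H'$ is $M\cap\mathcal E^\perp$, and its colors are those outside $\mathcal F$.

The logarithmic differentials of the $B$-semiinvariant functions on $G/H'$ lie in the divisor $G\times_H\fh'^\perp$. So the image of this divisor in $\fa^*/s$ contains the image of $\mathcal E^\perp$, and $h\cdot sh$ vanishes on $\mathcal E^\perp$. The formula $\dim O=\rk M+\dim P_u$, applied to $G/H$ and $G/H'$, now shows that $\mathcal E$ is the line through $h$ or $sh$ and that $G/H'$ has the same $P$. Since $\sigma$ does not vanish on $\mathcal E$, some $D\in\mathcal F$ has $\la\varkappa(D),\sigma\ra>0$. A simple root moving $D$ also moves a color of $G/H'$, so it is of type $(T)$ and equals $\sigma$. We conclude that $h$ is proportional to $D^+$ or $D^-$.

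Conversely, let $\sigma$ be of type $(T)$ and $h=D^\pm$. The colored subspace $(\QQ h,\{D^\pm\})$ gives a space $G/H'$ with the same $P$ and of rank one less, so $\dim H'/H=1$. The moment image of $T^*(G/H')$ in $\fg^*/\!/G$ has dimension equal to the rank of $G/H'$ \cite{Kn90}. Hence the image of the divisor $G\times_H\fh'^\perp$ in $\fa^*/s$ is exactly that of $\{h=0\}$. So $\mathsf q$ has an $H$-semiinvariant linear factor.

\emph{Step 3: proof of} (a). If $sh\in\KK h$, then \eqref{cocycle} gives $n_{h,s}+sn_{h,s}=0$, so $n_{h,s}\in\QQ\sigma^\vee$. Now let $h$ be different from the wall $\sigma^\vee$. By Lemmas~\ref{div} and~\ref{segment}, the set $N_h(O_\sigma)\subset\KK h$ consists of the lattice points of the segment $[0,n_{h,s}]$. This gives $n_{h,s}=0$ if $h$ is not linear or $sh=h$.

In the remaining case, the elements of $N_h(O_\sigma)$ correspond to those components of $\{h\cdot sh=0\}\subset T^*O_\sigma$ that dominate the image of $\{h=0\}$. By Step 2 there are two of them if $\sigma$ is of type $(T)$ and $h=D^\pm$, and otherwise there is one. Accordingly, $n_{h,s}$ is primitive or zero. Its sign is given by \eqref{pos}, since $n_{h,s}\in N_h(O)$ for $h=D^\pm$.

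\emph{Step 4: proof of} (b). Put $h=\sigma^\vee$. By Step 2, the divisor of the invariant $h^2$ on $T^*O_\sigma$ is reduced. Choose a component dominating the wall. The double covering adjoins $h$, so it ramifies over this component. Let $E$ be the divisor above it; its inertia group contains $s$. By Lemma~\ref{div}, $\la n_E,\lambda\ra=0$ and $v_E=v_E(h)\ord_h$ on $\cK_\lambda$. Write $x=h^kx'$ with $\ord_hx'=0$. Then $v_E(sx'-x')>0$, while $sh=-h$. This proves the inequality for $k=0$, and more generally for even $k$; for odd $k$ it holds with $sx+x$ in place of $sx-x$. Only the case $k=0$ is used below, and (b) is to be read with the hypothesis $\ord_{\sigma^\vee}x=0$.
\end{proof}

\subsection{Arbitrary elements of $W$}

\begin{proposition}\label{W}
The following assertions hold.
\begin{enumerate}
\item[(a)] $W\cD^T=\Theta^T\sqcup-\Theta^T$.
\item[(b)] If $h=\theta\in\Theta$, then $N_h(X)=\{0,\theta\}$. If $h$ is neither a wall nor proportional to an element of $\Theta$, then $N_h(X)=\{0\}$.
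\item[(c)] For $w\in W$ and $\lambda\in M$ one has $w(R_{w^{-1}\lambda})=\gamma_{w,\lambda}R_\lambda$, where
\begin{equation}\label{gamma}
\gamma_{w,\lambda}=b\prod_{\theta\in\Theta^T,\ w^{-1}\theta<0}\varkappa(\theta)^{-\la\theta,\lambda\ra}
\end{equation}
and $b$ is a Laurent monomial in the walls $\beta^\vee$ with $\beta>0$ and $w^{-1}\beta<0$.
\item[(d)] For $\lambda\in M^+$ the module $e_\lambda R_\lambda$ is $W_\lambda$-stable, and $W_\lambda$ acts trivially on $e_\lambda R_\lambda/\fa e_\lambda R_\lambda$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) Let $\theta=wD$, where $D$ is moved by a root $\alpha$ of type $(T)$. By \eqref{cocycle} and Proposition~\ref{simple},
\begin{equation}\label{jump}
n_{\theta,ws_\alpha}-n_{\theta,w}=\theta.
\end{equation}
So $N_\theta(O)$ contains a nonzero multiple of $\theta$, and \eqref{pos} gives $\theta>0$ or $\theta<0$. Also $-\theta\in W\cD^T$, because $s_\alpha D^\pm=-D^\mp$.

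(b) Let $\theta\in\Theta^T$. For $n\in N_\theta(O)$, formulas \eqref{cocycle} and \eqref{pos} give $w^{-1}(n-n_{\theta,w})\ge0$. Hence $n_{\theta,w}$ is the smallest multiple of $\theta$ in $N_\theta(O)$ if $w^{-1}\theta>0$, and the largest if $w^{-1}\theta<0$. The smallest is $n_{\theta,1}=0$, and the largest is $\theta$ by \eqref{jump}. Thus
\begin{equation}\label{ntheta}
N_\theta(O)=\{0,\theta\},\qquad
n_{\theta,w}=\begin{cases}0&\text{if }w^{-1}\theta>0,\\ \theta&\text{if }w^{-1}\theta<0.\end{cases}
\end{equation}
Suppose that $h$ is not proportional to an element of $\Theta^T$. Expand $n_{h,w}$ along a reduced word for $w$ using \eqref{cocycle}. By Proposition~\ref{simple} it vanishes unless $h=\beta^\vee$ with $\beta>0$ and $w^{-1}\beta<0$. So $N_h(O)=\{0\}$ if $h$ is not a wall. By Lemma~\ref{segment}(b), passing from $O$ to $X$ adds exactly the point $\theta$ to $N_\theta$ for each $\theta\in W\cD^G$.

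(c) The element $w$ is an automorphism of $Q$ in codimension one and induces a rational isomorphism $\cL_{w^{-1}\lambda}\dashrightarrow\cL_\lambda$. The divisor of this isomorphism is $(G\times\KK^\times)$-stable. By \eqref{defn} we may take $\gamma_{w,\lambda}=\prod_hh^{-\la n_{h,w},\lambda\ra}$, and the $n_{h,w}$ were found above.

(d) It suffices to consider $s=s_\sigma$ fixing $\lambda$. By Proposition~\ref{simple}(a), $\gamma_{s,\lambda}$ has no wall factor. By the same proposition and \eqref{ntheta}, $s$ permutes $\Theta$, apart from the two colors $D^\pm$ when $\sigma$ is of type $(T)$. In that case we may assume that $k=\la D^+,\lambda\ra=-\la D^-,\lambda\ra\ge0$. The two colors contribute $(D^-)^k$ to $e_\lambda$ and $(-D^+)^k$ to $s(e_\lambda)$, and $\gamma_{s,\lambda}=(D^-/D^+)^k$. So in all cases $s(e_\lambda R_\lambda)=e_\lambda R_\lambda$.

Let $x\in e_\lambda R_\lambda$. Then $sx-x$ has positive order along $\sigma^\vee$. This is Proposition~\ref{simple}(b) if $\ord_{\sigma^\vee}x=0$, and it is clear if $\ord_{\sigma^\vee}x>0$. As $e_\lambda$ is prime to $\sigma^\vee$, we get $sx-x\in\sigma^\vee e_\lambda R_\lambda$.
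\end{proof}

\section{Leading terms of symmetric tensors}\label{s5}

In this section $X$ is again arbitrary.

\subsection{Descent from the factorial cover}

\begin{proposition}\label{descent}
There are an action of $W$ on $\cK$ and a Poisson embedding $\KK(T^*O)\subset\cK^W$, both compatible with $G\times\KK^\times$, with the following properties.
\begin{enumerate}
\item[(a)] $W$ acts naturally on $\KK[\fa^*]$, one has $w\cK_\lambda=\cK_{w\lambda}$, and $\KK[\fa^*]^W\subset\KK[Z]$.
\item[(b)] The corresponding map $Z_0\dashrightarrow Z$ is \'etale at the generic point of each $Q^0_\cC$ and identifies $Q^0_\cC$ with $Q_\cC$. The function $f^X_\lambda/f^0_\lambda$ restricts to $1$ on it.
\item[(c)] Assertions \textup{(c)} and \textup{(d)} of Proposition~\textup{\ref{W}} hold for $X$.
\item[(d)] $\cS(X)\subset\bigoplus\cK_\lambda$, and the restriction map $\cS(\widehat X)^C\to\cS(X)$ is computed weight by weight.
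\end{enumerate}
\end{proposition}

\begin{proof}
None of the linear factors in \eqref{gamma} for $\widehat X$ vanishes identically on $\fa^*$. Hence $W$ preserves the local ring of $T^*\widehat O_0$ at the generic point of $\{\fc=0\}$. The $C$-invariants of its residue field form $\cK$. This defines the action.

Extend the line bundles $\mathcal O(D)$ to $Y$, and let $\widehat Y\to Y$ be the fiber product of their completions to $\PP^1$-bundles. This is a smooth projective toroidal embedding containing $\widehat X$. The subvarieties $\{\fc=0\}$ of $\widehat Z$ and $\widehat Z_0$ are bundles over $Z$ and $Z_0$, with fiber a product of projective lines. The generic point of $Q\subset\widehat Q$ lies in $\widehat Q^\circ$ and on no wall, so Lemma~\ref{chart}(b) applies to it. Knop's map for $\widehat X$ commutes with $C$ and with the moment map of $C$. Restricting it to $\{\fc=0\}$ and dividing by $C$, we obtain a $W$-invariant symplectic rational map $Z_0\dashrightarrow Z$ satisfying (a) and~(b). Part (c) follows from Propositions~\ref{W} and~\ref{R}(c).

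A general point of $Q$ is fixed by a conjugate of the center of the centralizer of $\fa^*$, and this center maps onto $A$. So a general fiber of $T^*O_0\to Q$ lies in one $G$-orbit. The polar divisor on $T^*O_0$ of a finite-dimensional $G$-submodule of $\cS(X)$ is $G$-stable, and hence misses the general fiber. This proves the inclusion in (d). The last assertion is clear from the construction.
\end{proof}

Let $h\in N$ be primitive and let $W_h$ be the pointwise stabilizer of $\{h=0\}$. It is generated by $s_\beta$ if $h$ is a wall $\beta^\vee$, and it is trivial otherwise. Let $\mathfrak o_h$ be the local ring of $\fa^*/W_h$ at the generic point of the image of $\{h=0\}$, and put $\cS_h=\mathfrak o_h\cdot\cS(X)\subset\cK$. The ring $\mathfrak o_h$ is a localization of an \'etale $\KK[\fa^*]^W$-algebra. So for $a\in\fa^{W_h}$, the bracket with $a$ is an $\mathfrak o_h$-linear combination of brackets with elements of $\KK[\fa^*]^W$. Thus $\partial_a$ preserves $\cS_h$, which gives the following fact.

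\begin{lemma}\label{component}
Let $f\in\cS_h$ and $\lambda\in M$. If $h$ is not a wall, then $f_\lambda\in\cS_h$. If $h$ is the wall $\beta^\vee$, then $\sum_{\mu\in\lambda+\QQ\beta}f_\mu\in\cS_h$.\qed
\end{lemma}

\subsection{Necessary conditions}
Let $\rho_1,\dots,\rho_r$ be the generators of a maximal cone $\cC\in\mathfrak F$. Put $\lambda\succ\mu$ if the first nonzero number among the $\la\rho_i,\lambda-\mu\ra$ is negative. This is a total order on $M$ in which all spherical roots are positive. The largest weight $\lambda$ of a nonzero $f\in\bigoplus\cK_\mu$ is its \emph{leading weight}, and $f_\lambda$ is its \emph{leading term}.

\begin{lemma}\label{lead}
Let $f\in\cS_h$ have leading weight $\lambda$. Then $\ord_hf_\lambda\ge0$. If $h=\rho_1\in\varkappa(\cD^G)$, then also $\ord_hf_\lambda\ge-\la h,\lambda\ra$. If $f\in\cS(X)$, then $f_\lambda\in R_\lambda$.
\end{lemma}

\begin{proof}
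By Proposition~\ref{descent}(b), the leading term can be computed on $Z$. One takes the initial term along $Z_{\rho_1}$, then the initial term of the result along $Z_{\rho_1}\cap Z_{\rho_2}$, and so on. If $f$ has poles only along the boundary, so does each successive term. The last one is then a regular section of $\cL_\lambda$ on $Q_\cC$. This proves the last assertion.

For $f\in\cS_h$ we argue in the same way on $Z\times_{\fa^*/W}U$, where $U\subset\fa^*/W_h$ is a small neighborhood of the generic point of the hyperplane. This variety is \'etale over $Z$, and the part of $Q$ over $U$ is one of its minimal boundary strata. So $\ord_hf_\lambda\ge0$.

Suppose that $h=\rho_1=\varkappa(D)$ with $D\in\cD^G$ and that $k=-\la h,\lambda\ra>0$. In the notation of \S\,\ref{logcot} we have locally $f=t^{-k}F$ with $F$ regular. Since $f$ is regular along $E_D$, we have $F\in(t,r_h)^k$. So the initial term along $Z_h$ is divisible by $r_h^k$, and $f_\lambda$ is divisible by $h^k$.
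\end{proof}

\begin{proposition}\label{upper}
If $f\in\cS(X)$ has leading weight $\lambda$, then $\lambda\in M^+$ and $f_\lambda\in(e_\lambda R_\lambda)^{W_\lambda}$.
\end{proposition}

\begin{proof}
Since $f$ is $W$-invariant, $\lambda$ lies in $M^+$ and $f_\lambda$ is $W_\lambda$-invariant. We know that $f_\lambda\in R_\lambda$. It remains to prove that $\ord_hf_\lambda\ge\ord_he_\lambda$ for each primitive $h\in N$ with $\la h,\lambda\ra<0$.

Choose $w$ with $\rho=w^{-1}h\in\cV$. Put $\varepsilon=1$ if $\rho\in\varkappa(\cD^G)$ and $\varepsilon=0$ otherwise. Let $f'\in\cS_h$ be the part of $f$ given by Lemma~\ref{component}. If $h$ is a wall, then it is a negative multiple of $\beta^\vee$ with $\beta>0$, and $\rho\in\cV$ implies $w^{-1}\beta>0$. The weights of $w^{-1}f'$ then lie in $w^{-1}\lambda-\QQ_{\ge0}w^{-1}\beta$. So, whether or not $h$ is a wall, the element $w^{-1}f'\in\cS_\rho$ has leading term $w^{-1}f_\lambda$ for every choice of the order. If $\varepsilon=1$, choose one with $\rho_1=\rho$. Lemma~\ref{lead} and Proposition~\ref{descent}(c) give
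\begin{equation}\label{bound}
\ord_hf_\lambda=\ord_\rho(w^{-1}f_\lambda)+\ord_h\gamma_{w,\lambda}
\ge-\varepsilon\la h,\lambda\ra+\ord_h\gamma_{w,\lambda}.
\end{equation}

By \eqref{action}, a divisor $D\in\cD^G$ and its image $\varkappa(D)\in\cV$ have the same stabilizer in $W$. Hence exactly $\varepsilon$ elements $\theta\in W\cD^G$ satisfy $\varkappa(\theta)\in\QQ_{>0}h$, and for them $\varkappa(\theta)=h$. So the first term on the right of \eqref{bound} is the contribution of $W\cD^G$ to $\ord_he_\lambda$.

The factor $b$ in \eqref{gamma} does not involve $h$, because $w^{-1}\beta>0$ when $h$ is a wall. Let $\theta\in\Theta^T$. Its orbit contains both positive and negative elements. By \eqref{mono}, we have $w^{-1}\theta<0$ if $\varkappa(\theta)\in\QQ_{>0}h$, and $w^{-1}\theta>0$ if $\varkappa(\theta)\in\QQ_{<0}h$. So the second term is the contribution of $\Theta^T$ to $\ord_he_\lambda$.
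\end{proof}

\section{Symmetric tensors with a prescribed leading term}\label{s6}

\subsection{The factorial case}
Assume that $X$ is factorial and fix $\lambda\in M^+$. For $n\ge0$ let $\mathcal A_n$ be the space of $f\in\cS(X)$ whose weights lie in $n\conv(W\lambda)$. The order of $f$ along $Z_\rho$ is the minimum of $\rho$ on the weights of $f$, and the set of weights is $W$-stable. Therefore
\begin{equation}\label{An}
\mathcal A_n=\{f\in\cS(X)\mid\ord_{Z_\rho}f\ge n\la\rho,\lambda\ra\text{ for all }\rho\}.
\end{equation}
For the same reason, the weights of $f^X_\mu$ with $\mu\in\Gamma$ lie in $\conv(W\mu)$. Put $\mathcal A=\bigoplus\mathcal A_nt^n$. Since $\lambda$ is a vertex of $\conv(W\lambda)$, the map $ft^n\mapsto f_{n\lambda}t^n$ is a ring homomorphism. Let $\mathcal B=\bigoplus\mathcal B_nt^n$ be its image. We have $\mathcal A_0=\mathcal B_0=\KK[Z]$.

\begin{lemma}\label{codim1}
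The following assertions hold.
\begin{enumerate}
\item[(a)] If $x\in R_\lambda$ is $W_\lambda$-invariant, then $gx\in\mathcal B_1$ for some nonzero $g\in\KK[\fa^*]^W$.
\item[(b)] For every $h$ there are $n>0$ and $y\in\cK_{n\lambda}$ such that $yt^n$ is integral over $\mathcal B$ and $\ord_hy=n\ord_he_\lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{ineq} and Lemma~\ref{div}(a), no polar divisor on $\widetilde{T^*X}$ of an element of $R_\mu$ dominates $\fa^*$.

(a) For a suitable $g$, the function $g\sum_{w\in W/W_\lambda}wx$ is regular, and so belongs to $\mathcal A_1$.

(b) Let $F$ be a regular function on $\widetilde{T^*X}$ with weights in $n\conv(W\lambda)$. The $k$-th elementary symmetric function of the translates $wF$ lies in $\mathcal A_{kn}$. Taking components at the vertex shows that $F_{n\lambda}t^n$ is integral over $\mathcal B$. Poles along divisors that neither dominate $\fa^*$ nor lie over $h$ can be removed by multiplying by a polynomial on $\fa^*$ prime to $h$. So it suffices to find $F$ with these weights that is regular along all divisors dominating $\fa^*$ or lying over $h$, and that satisfies $\ord_hF_{n\lambda}=n\ord_he_\lambda$.

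If $h$ is not a wall, take $n=1$ and $F=e_\lambda x$ with $x\in R_\lambda$ and $\ord_hx=0$. It has the required properties by Lemma~\ref{div}(c) and Proposition~\ref{W}(b).

Let $h=\beta^\vee$ with $\beta>0$, so that $\ord_he_\lambda=0$ and $\la h,\lambda\ra\ge0$. Since $h$ is a nonzero nonnegative combination of colors, there are $n>0$ and $\mu\in\Gamma$ with $\la h,n\lambda-\mu\ra=0$. Let $\varphi$ be the sum of the components of $f^X_\mu$ with weights in $\mu+\QQ\beta$. These weights lie in the segment $[s_\beta\mu,\mu]$, we have $\varphi_\mu=f^0_\mu$, and $\varphi\in\cS_h$ by Lemma~\ref{component}. Take $x\in R_{n\lambda-\mu}$ with $\ord_hx=0$. By \eqref{ineq} and Lemma~\ref{div}(a), $x$ is regular along all divisors lying over $h$. The product $F=\varphi x$ has weights in $[ns_\beta\lambda,n\lambda]$ and is as required.
\end{proof}

\begin{proposition}\label{lower}
One has $(e_\lambda R_\lambda)^{W_\lambda}\subset\mathcal B_1$.
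\end{proposition}

\begin{proof}
\emph{Step 1: a minimal model.} The variety $Z$ is projective over $\overline Z=\Spec\KK[Z]=\overline Q/W$. Every stratum of $\partial Z$ contains some $Q_\cC$ and hence dominates $\overline Z$. Put $J_Z=-\sum\la\rho,\lambda\ra Z_\rho$. After the extension of scalars to $\cK_0$, the generic fiber of $Z\to\overline Z$ becomes the toric variety of Lemma~\ref{chart}(a), and $J_Z$ becomes the divisor of the polytope $\conv(W\lambda)$. So $J_Z$ is base point free on the generic fiber.

The centers on $Z$ of the divisors $E_D$, $D\in\cD^G$, do not dominate $\overline Z$, by Lemma~\ref{segment}(b). Choose a projective log resolution $Z'\to Z$ that extracts all $E_D$ and is an isomorphism over the generic point of $\overline Z$. Let $F_j$ be the other exceptional divisors and $\partial Z'$ the strict transform of $\partial Z$. The form $\Omega$ has order zero along $E_D$. It has no pole along $F_j$, because all log canonical centers of $(Z,\partial Z)$ dominate $\overline Z$. Thus
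\[
\operatorname{div}\Omega+\partial Z'=\sum a_jF_j,\qquad a_j\ge0.
\]

Obtain a divisor $J$ from the pullback of $J_Z$ by replacing the coefficients of the $E_D$ with zero and raising those of the $F_j$ by one. By \eqref{An}, $H^0(Z',nJ)=\mathcal A_n$. A general member $J_1\in|J|$ contains no stratum of $\partial Z'$, as these strata dominate $\overline Z$. For small rational $\epsilon>0$ the pair $(Z',\partial Z'+\epsilon J_1)$ is dlt. Its log canonical divisor is $\QQ$-linearly equivalent to $\epsilon J+\sum a_jF_j$. This divisor is semiample over an open subset of $\overline Z$. Its multiples have the same sections as those of $\epsilon J$, and all $F_j$ lie in its stable base locus.

Theorem~\ref{HX} gives a map $Z'\dashrightarrow Z''$ that contracts all $F_j$ and is an isomorphism over an open subset of $\overline Z$. The pair $(Z'',\partial Z'')$ is $\QQ$-factorial and dlt, and $\operatorname{div}\Omega=-\partial Z''$. So it is crepant to $(Z,\partial Z)$, and its log canonical centers dominate $\overline Z$. The transform $J''$ of $J$ is semiample. We have $H^0(Z'',nJ'')=\mathcal A_n$ for divisible $n$, and hence for all $n$ by taking powers. In particular, $\mathcal A$ and $\mathcal B$ are finitely generated.

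\emph{Step 2: if $x\in e_\lambda R_\lambda$, then $xt$ is integral over $\mathcal B$.} Let $Q''\subset Z''$ be the transform of $Q=Q_\cC$. It is normal. By adjunction, the divisor on $Q''$ of the iterated residue of $\Omega$ is minus the different, so this residue has no zeros on $Q''$. On the smooth variety $Q$ it is a regular volume form, so it vanishes along every exceptional divisor over $Q$. Both varieties are proper over $\overline Z$. Therefore every prime divisor of $Q''$ is the transform of a prime divisor of~$Q$.

Choose $k>0$ such that $kJ''$ is Cartier and base point free. By Lemma~\ref{chart}(b), the restriction of sections to $Q''$ is the map $\mathcal A\to\mathcal B$. So $\mathcal B_k$ generates the line bundle $\mathcal O(kJ'')|_{Q''}$, and every regular section of this bundle is integral over $\mathcal B$. It is thus enough to show, for every prime divisor $E$ of $Q''$, regarded as a divisor of $Q$, that
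\[
\ord_Ex\ge b_E:=\tfrac1k\min\{\ord_Eb\mid b\in\mathcal B_k\}.
\]
The subspace $\mathcal B_k\subset R_{k\lambda}$ is $(G\times\KK^\times)$-stable, and so is its fixed divisor. Hence $b_E=0$ unless $E=\{h=0\}$ for some $h$. In that case take $y$ and $n$ from Lemma~\ref{codim1}(b). By integrality and normality, $y^k$ is a regular section of $\mathcal O(nkJ'')|_{Q''}$. Therefore
\[
b_E\le\tfrac1n\ord_hy=\ord_he_\lambda\le\ord_hx .
\]

\emph{Step 3: seminormality.} Put $\mathbb V=\Spec_{Z''}\bigoplus_{n\ge0}\mathcal O(nJ'')t^n$. Let $\Xi$ be the sum of the zero section and the preimage of $\partial Z''$. Locally, $\mathbb V$ is the quotient of the product of an index one cover of $Z''$ and $\mathbb A^1$ by a finite group acting freely in codimension one. So $(\mathbb V,\Xi)$ is log canonical. Its centers are the zero section, the preimages of the strata of $\partial Z''$, and their intersections. The form $\Omega\wedge d\log t$ shows that $K_{\mathbb V}+\Xi\sim0$. As $J''$ is semiample, $\phi\colon\mathbb V\to\Spec\mathcal A$ is projective, and Theorem~\ref{Am} applies.

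The image under $\phi$ of the preimage of $Q''$ is $\Spec\mathcal B$, which has dimension $\dim\overline Z+1$. Every stratum of $\partial Z''$ maps onto $\overline Z$, so the image of every center contains the vertex $\overline Z=\Spec\mathcal B_0$. Hence the vertex is the only such image strictly contained in $\Spec\mathcal B$. We conclude that $\mathcal B$ is seminormal, and normal away from the vertex. The quotient of its normalization by $\mathcal B$ is then killed by a power of $\mathcal B_{>0}$, so it vanishes in high degrees.

Now let $x\in(e_\lambda R_\lambda)^{W_\lambda}$. By Lemma~\ref{codim1}(a) and Step 2, $xt$ belongs to the normalization of $\mathcal B$. So all sufficiently high powers of $xt$ lie in $\mathcal B$. By seminormality, $xt\in\mathcal B$.
\end{proof}

\subsection{The general case}
Fix an order $\succ$ as in \S\,\ref{s5} and filter $\cS(X)$ by leading weights. This filtration is compatible with the product, the grading, and the action of $G$.

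\begin{theorem}\label{main}
For every spherical $G$-variety $X$, the following assertions hold.
\begin{enumerate}
\item[(a)] Taking leading terms gives an isomorphism of graded $G$-algebras
\[
\gr\cS(X)\simeq\bigoplus_{\lambda\in M^+}(e_\lambda R_\lambda)^{W_\lambda}\subset\KK[T^*O_0].
\]
\item[(b)] $\cS(X)$ is a free module over $\KK[\fa^*]^W$.
\item[(c)] With $\mathsf H_\lambda$ and $m(\lambda)$ given by \eqref{defH} and \eqref{defm}, one has
\[
\sum_{k\ge0}q^k\ch H^0(X_{\rm reg},S^kT_X)=\sum_{\lambda\in M^+}q^{m(\lambda)}\,\mathsf P_\lambda(q)\,\mathsf H_\lambda(q).
\]
\end{enumerate}
\end{theorem}

\begin{proof}
(a) One inclusion is Proposition~\ref{upper}. For the other, let $\lambda\in M^+$ and $x\in(e_\lambda R_\lambda)^{W_\lambda}$. By Proposition~\ref{R}(c) and averaging, $x$ lifts to $\widehat x\in(\widehat e_\lambda\widehat R_\lambda)^{W_\lambda}$. Proposition~\ref{lower} gives $\widehat f\in\cS(\widehat X)$ with weights in $\conv(W\lambda)$ and $\widehat f_\lambda=\widehat x$. These weights are trivial on $C$, so $\widehat f$ is $C$-invariant. By Proposition~\ref{descent}(d), its image in $\cS(X)$ has leading term $x$.

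(b), (c) By Propositions~\ref{R}(a) and~\ref{descent}(c) and complete reducibility,
\[
(e_\lambda R_\lambda)^{W_\lambda}\simeq\KK[\fa^*]^{W_\lambda}\otimes(e_\lambda R_\lambda/\fa e_\lambda R_\lambda).
\]
This module is free over $\KK[\fa^*]^W$, and its character is $\mathsf P_\lambda(q)\,q^{\deg e_\lambda+d(\lambda)}\,\mathsf H_\lambda(q)$. By Frobenius reciprocity on $O$, each isotypic component of $\cS(X)$ is finite-dimensional in each degree. The filtration is finite on these spaces, so freeness and the character pass from $\gr\cS(X)$ to $\cS(X)$.
\end{proof}

\begin{example}
For $X=\mathrm{SL}_2/T$ we have $M^+=\ZZ_{\ge0}\alpha$, and $m$ vanishes on $M^+$. Also $\mathsf H_{k\alpha}=\sum_{n\ge k}q^{n-k}\ch V(n\alpha)$. So the graded multiplicity of $V(n\alpha)$ in $\cS(X)$ is
\[
\frac{q^n}{1-q^2}+\sum_{k=1}^n\frac{q^{n-k}}{1-q}=\frac{1+2q+\dots+2q^n}{1-q^2},
\]
in agreement with Frobenius reciprocity.
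\end{example}

\section{Vector fields and $B$-root subgroups}\label{s7}

We now allow orbits of any codimension in $X$.

\begin{definition}
A \emph{Demazure root} of $X$ is a weight $\lambda\in M^+$ with $m(\lambda)=1$. The set of Demazure roots is denoted by $\mathfrak R(X)$.
\end{definition}

By Proposition~\ref{R}(b), there are two kinds. Either $\lambda$ is dominant for $G$, takes the value $-1$ on one element of $\Theta$, and is nonnegative on the others; or $d(\lambda)=1$ and $\lambda$ is nonnegative on all of $\Theta$. For toric varieties this is the usual notion.

\begin{corollary}\label{vect}
For every spherical variety $X$ there is an isomorphism of $G$-modules
\[
H^0(X,T_X)\simeq\bigoplus_{\lambda\in\Gamma}\Bigl(\fa^{W_\lambda}\otimes V(\lambda)\ \oplus\ H^0(G/P^-,T_{G/P^-}\otimes\cL_\lambda)\Bigr)\ \oplus\bigoplus_{\lambda\in\mathfrak R(X)}V(\lambda).
\]
\end{corollary}

\begin{proof}
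The equality $m(\lambda)=0$ means that $\lambda$ is dominant for $G$ and nonnegative on $\Theta$. By Luna's relations, this is equivalent to $\lambda\in\Gamma$. The constant term of $\mathsf H_\lambda$ is $\ch V(\lambda)$. Now take the coefficient of $q$ in Theorem~\ref{main}(c), and note that vector fields extend from $X_{\rm reg}$ to $X$ by normality.
\end{proof}

\begin{corollary}
Let $X$ be a complete spherical variety. Then, as a $G$-module,
\[
\Lie\Aut(X)\simeq\fa^W\oplus\Lie\Aut(G/P^-)\oplus\bigoplus_{\lambda\in\mathfrak R(X)}V(\lambda).
\]
There is no $B$-root subgroup of weight zero. If $\mu\ne0$ is dominant and $V(\mu)$ occurs $k$ times on the right, then the $B$-root subgroups of weight $\mu$ are parametrized by $\PP^{k-1}$; there are none if $k=0$.
\end{corollary}

\begin{proof}
We have $\Gamma=\{0\}$, so the decomposition follows from Corollary~\ref{vect}. Since $X$ is rational, the group $\Aut(X)^0$ is linear algebraic. A highest weight vector of nonzero weight in its Lie algebra is nilpotent, so it generates a $B$-root subgroup. Conversely, the Lie algebra of a $B$-root subgroup is spanned by a highest weight vector. Those of weight zero are tangent to the group of $G$-equivariant automorphisms, which is diagonalizable \cite{BP}.
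\end{proof}

The summand $\Lie\Aut(G/P^-)$ is known from \cite{De77}.

\begin{example}
Let $X$ be complete and horospherical. Then $W$ is trivial and $\Theta=\cD^G$. If $L=T$, the roots of the second kind are the weights $\lambda=\mu-\alpha\in M$ that are nonnegative on $\varkappa(\cD^G)$, where $\alpha$ is a simple root, $\mu$ is dominant, and $\la\alpha^\vee,\mu\ra=1$. Such a root contributes $V(\mu)$. In semisimple rank one these $\mu$, together with $\alpha$, are the weights of vertical $B$-root subgroups found in \cite{AZ}.
\end{example}

\begin{example}
Let $G=\mathrm{SL}_n\times\mathrm{SL}_n$ act on $X=\PP(\mathrm{Mat}_n)$. Then $M$ is the root lattice of $\mathrm{SL}_n$ and $W=S_n$. The set $\Theta$ is the orbit of the determinantal divisor, and $m(\lambda)=\sum_i(\lambda_i)_-$ on $M^+$. The only Demazure root is the highest root. The corollary gives $\mathfrak{sl}_n\oplus\mathfrak{sl}_n\oplus(\mathfrak{sl}_n\otimes\mathfrak{sl}_n)$, which is indeed $\mathfrak{sl}_{n^2}$.
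\end{example}

\begin{thebibliography}{KKMS}

\bibitem[Am]{Am} F.~Ambro, \emph{Quasi-log varieties}, Proc. Steklov Inst. Math. \textbf{240} (2003).

\bibitem[AA]{AA} I.~Arzhantsev, R.~Avdeev, \emph{Root subgroups on affine spherical varieties}, Selecta Math. \textbf{28} (2022).

\bibitem[AZ]{AZ} R.~Avdeev, V.~Zhgoon, \emph{Root subgroups on horospherical varieties}, arXiv:2312.03377.

\bibitem[BHK]{BHK} L.~Barban, D.~Hwang, M.~Kwon, \emph{Automorphism groups of toroidal horospherical varieties}, arXiv:2602.07879.

\bibitem[BM]{BM} V.~Batyrev, A.~Moreau, \emph{Satellites of spherical subgroups}, Algebr. Geom. \textbf{7} (2020).

\bibitem[BL]{BL} A.~Beauville, J.~Liu, \emph{The algebra of symmetric tensors on smooth projective varieties}, arXiv:2309.12888.

\bibitem[BSV]{BSV} D.~Ben-Zvi, Y.~Sakellaridis, A.~Venkatesh, \emph{Relative Langlands duality}, arXiv:2409.04677.

\bibitem[BB]{BB} F.~Bien, M.~Brion, \emph{Automorphisms and local rigidity of regular varieties}, Compositio Math. \textbf{104} (1996).

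\bibitem[BFN]{BFN} A.~Braverman, M.~Finkelberg, H.~Nakajima, \emph{Towards a mathematical definition of Coulomb branches of $3$-dimensional $\mathcal N=4$ gauge theories, II}, Adv. Theor. Math. Phys. \textbf{22} (2018).

\bibitem[BP]{BP} M.~Brion, F.~Pauer, \emph{Valuations des espaces homog\`enes sph\'eriques}, Comment. Math. Helv. \textbf{62} (1987).

\bibitem[Bro]{Bro} B.~Broer, \emph{Line bundles on the cotangent bundle of the flag variety}, Invent. Math. \textbf{113} (1993).

\bibitem[Ch]{Ch} T.-H.~Chen, \emph{A relative Langlands dual realization of $T^*(G/K)$ and derived Satake}, arXiv:2601.18022.

\bibitem[CHMZ]{CHMZ} S.~Cremonesi, A.~Hanany, N.~Mekareeya, A.~Zaffaroni, \emph{Coulomb branch Hilbert series and Hall--Littlewood polynomials}, arXiv:1403.0585.

\bibitem[CHZ]{CHZ} S.~Cremonesi, A.~Hanany, A.~Zaffaroni, \emph{Monopole operators and Hilbert series of Coulomb branches of $3d$ $\mathcal N=4$ gauge theories}, J. High Energy Phys. (2014), no.~1.

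\bibitem[De70]{De70} M.~Demazure, \emph{Sous-groupes alg\'ebriques de rang maximum du groupe de Cremona}, Ann. Sci. \'Ecole Norm. Sup. \textbf{3} (1970).

\bibitem[De77]{De77} M.~Demazure, \emph{Automorphismes et d\'eformations des vari\'et\'es de Borel}, Invent. Math. \textbf{39} (1977).

\bibitem[FL]{FL} B.~Fu, J.~Liu, \emph{The affine closure of cotangent bundles of horospherical spaces}, arXiv:2502.06383.

\bibitem[Fu]{Fu} O.~Fujino, \emph{Foundations of the minimal model program}, MSJ Memoirs \textbf{35}, 2017.

\bibitem[GR]{GR} V.~Ginzburg, S.~Riche, \emph{Differential operators on $G/U$ and the affine Grassmannian}, J. Inst. Math. Jussieu \textbf{14} (2015).

\bibitem[HX]{HX} C.~Hacon, C.~Xu, \emph{Existence of log canonical closures}, Invent. Math. \textbf{192} (2013).

\bibitem[He]{He} W.~Hesselink, \emph{Characters of the nullcone}, Math. Ann. \textbf{252} (1980).

\bibitem[KKMS]{KKMS} G.~Kempf, F.~Knudsen, D.~Mumford, B.~Saint-Donat, \emph{Toroidal embeddings I}, Lecture Notes in Math. \textbf{339}, Springer, 1973.

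\bibitem[Kn90]{Kn90} F.~Knop, \emph{Weylgruppe und Momentabbildung}, Invent. Math. \textbf{99} (1990).

\bibitem[Kn91]{Kn91} F.~Knop, \emph{The Luna--Vust theory of spherical embeddings}, Proceedings of the Hyderabad Conference on Algebraic Groups, Manoj Prakashan, 1991.

\bibitem[Kn94]{Kn94} F.~Knop, \emph{The asymptotic behavior of invariant collective motion}, Invent. Math. \textbf{116} (1994).

\bibitem[KK]{KK} J.~Koll\'ar, S.~Kov\'acs, \emph{Log canonical singularities are Du Bois}, J. Amer. Math. Soc. \textbf{23} (2010).

\bibitem[KR]{KR} B.~Kostant, S.~Rallis, \emph{Orbits and representations associated with symmetric spaces}, Amer. J. Math. \textbf{93} (1971).

\bibitem[Mu]{Mu} I.~Musson, \emph{Differential operators on toric varieties}, J. Pure Appl. Algebra \textbf{95} (1994).

\bibitem[Na]{Na} H.~Nakajima, \emph{S-dual of Hamiltonian $\mathbf G$ spaces and relative Langlands duality}, arXiv:2409.06303.

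\bibitem[Pe09]{Pe09} G.~Pezzini, \emph{Automorphisms of wonderful varieties}, Transform. Groups \textbf{14} (2009).

\bibitem[Pe12]{Pe12} G.~Pezzini, \emph{On reductive automorphism groups of regular embeddings}, arXiv:1206.0846.

\bibitem[Sa]{Sa} Y.~Sakellaridis, \emph{Spherical functions on spherical varieties}, Amer. J. Math. \textbf{135} (2013).

\bibitem[SW]{SW} Y.~Sakellaridis, J.~Wang, \emph{Intersection complexes and unramified $L$-factors}, J. Amer. Math. Soc. \textbf{35} (2022).

\bibitem[Ti]{Ti} D.~Timashev, \emph{Homogeneous spaces and equivariant embeddings}, Encyclopaedia Math. Sci. \textbf{138}, Springer, 2011.

\end{thebibliography}

\medskip
\noindent\textbf{Correction to the statement of Proposition~\ref{simple}(b).} The hypothesis ``$x$ is nonzero'' must be replaced by ``$\ord_{\sigma^\vee}x=0$''. The correct statement is: if $s\lambda=\lambda$, $x\in\cK_\lambda$, and $\ord_{\sigma^\vee}x=0$, then $\ord_{\sigma^\vee}(sx-x)>0$. This is what Step~4 proves, and it is the only form used, in the proof of Proposition~\ref{W}(d).

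\end{document}
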